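\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfF}{\mathbf{F}}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Exponentially Small H\"older Exponents for the $p$-Laplace System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the optimal interior regularity of solutions $h\colon\R^d\to\R^n$ of the $p$-Laplace system
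\[
 -\divergence(A(\nabla h)):=-\divergence(|\nabla h|^{p-2}\nabla h)=0 .
\]
By Uhlenbeck's theorem $\nabla h$ is H\"older continuous. We prove that the best exponent is at most $p^{-1}\exp(-c\min\{p,d,n\})$ as soon as $p$, $d$ and $n$ exceed an absolute constant. Hence the $C^{p'}$-conjecture is false for systems, even without a force term, and the flux $A(\nabla h)$ need not be Lipschitz continuous for $p>2$. The $C^1$-conjecture of Balci, Diening and Weimar fails in the degenerate range as well, and the smallness restriction in their higher order Calder\'on-Zygmund estimates cannot be removed for systems. Our examples are homogeneous maps which consist of three almost linear pieces. They are found by a shooting argument with two parameters.
\end{abstract}

\keywords{$p$-Laplace system; $p$-harmonic maps; optimal regularity; $C^{p'}$-conjecture}
\subjclass[2020]{35J92, 35B65, 35J47, 34B16}

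\maketitle

\section{Introduction}

This paper deals with the limits of regularity for weak solutions of the $p$-Poisson system
\begin{equation}\label{eq:plap}
 -\divergence(A(\nabla u)):=-\divergence(|\nabla u|^{p-2}\nabla u)=-\divergence F\qquad\text{in }\Omega .
\end{equation}
Here $\Omega\subset\R^d$ is open, $2<p<\infty$, $u\colon\Omega\to\R^n$, and $|\cdot|$ is the Euclidean (Frobenius) norm. Solutions with $F=0$ are called $p$-harmonic and are denoted by $h$.

Non-linear Calder\'on-Zygmund theory asks for which spaces $\mathbf X$ the implication
\begin{equation}\label{eq:CZ}
 F\in\mathbf X\quad\Longrightarrow\quad A(\nabla u)\in\mathbf X
\end{equation}
holds locally. It is true for $L^r$ with $p'\le r<\infty$ and for $\mathrm{BMO}$, see \cite{Iwa83,DiBMan93,DKS12}. It is also true for $C^{0,s}$ if $s$ is below a threshold depending on $p$, $d$ and $n$, see \cite{DKS12,BCDKS18}. This threshold comes from the theorem of Ural'tseva \cite{Ura68} and Uhlenbeck \cite{Uhl77}, by which $\nabla h\in C^{0,\alpha}_{\rm loc}$ for some $\alpha>0$. For $d=2$ and $n=1$ Iwaniec and Manfredi \cite{IwaMan89} found the best $\alpha$. It is larger than $\frac1{p-1}$ and tends to $\frac13$ as $p\to\infty$. In this planar scalar case Balci, Diening and Weimar \cite{BDW20} proved \eqref{eq:CZ} in the Besov and Triebel-Lizorkin scales for every smoothness $s\in(0,1)$. For general $d$ and $n$ they need $s$ to be small. They conjectured that $V(\nabla h):=|\nabla h|^{\frac{p-2}2}\nabla h$ is of class $C^1$, with linearly decaying oscillations, for all $p$, $d$ and $n$ \cite[Conjecture~2.28]{BDW20}. For $p>2$ this would remove the restriction on $s$.

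The decisive question is whether $\alpha$ can be taken as large as $\frac1{p-1}$. The same question underlies the $C^{p'}$-conjecture, which predicts $u\in C^{1,\frac1{p-1}}_{\rm loc}$ if $\divergence F$ is bounded. So far the evidence for $p>2$ has been positive. For scalar equations the $C^{p'}$-conjecture was proved in the plane by Ara\'ujo, Teixeira and Urbano \cite{ATU17}. In every dimension it was recently proved for $p$ close to $2$ by Lee and Lee \cite{LeeLee26} and for large $p$ by Ma, Wang and Zhu \cite{MWZ26}. For systems, the least regular examples known to us are those of Balci, Behn, Diening and Storn \cite{BBDS26}. They disprove the conjecture on $V(\nabla h)$ for $p<2$; scalar counterexamples for $p$ slightly below $2$ are due to Kauranen and Siltakoski \cite{KauSil26}. For $p\ge2$, however, all examples of \cite{BBDS26} satisfy $A(\nabla h)\in C^1$, and the worst ones have $(p-1)\alpha\to d+1$ as $p\to\infty$. It is asked there whether this and other properties of the planar scalar case persist for general $d$ and $n$.

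We show that the answer is negative, and by a wide margin. Let $\alpha^*(p,d,n)$ be the supremum of all $\alpha\le1$ such that every $p$-harmonic map from a domain in $\R^d$ to $\R^n$ belongs to $C^{1,\alpha}_{\rm loc}$. In Theorem~\ref{thm:main} we prove that there are absolute constants $c,M>0$ with
\begin{equation}\label{eq:main}
 \alpha^*(p,d,n)\le\frac1p\exp\bigl(-c\min\{p,d,n\}\bigr)\qquad\text{whenever }\min\{p,d,n\}\ge M .
\end{equation}
Thus, in fixed dimensions $d,n\ge M$, the exponent $\frac1{p-1}$ fails for every $p\ge M$. If $d,n\ge p$, in particular in the conformally invariant case $p=d=n$, then Uhlenbeck's exponent is exponentially small in $p$. As a consequence there is no $s>0$ for which \eqref{eq:CZ} holds with $\mathbf X=C^{0,s}$ for all $p>2$, $d$ and $n$. We refer to Theorem~\ref{thm:transfer} for the Besov and Triebel-Lizorkin scales. Our constant $M$ is large and we do not compute it. The examples are genuinely vectorial and do not decide the remaining scalar cases of the $C^{p'}$-conjecture.

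Let us describe the idea, which is not needed for the proofs. The function $|\nabla h|^p$ is a subsolution of a linear equation with coefficients $\delta_{ij}+(p-2)\,\partial_ih\cdot\partial_jh/|\nabla h|^2$. For large $p$ these are very anisotropic, and the preferred directions depend on $h$. We write $x=(x',x'')\in\R^m\times\R^m$ and construct a homogeneous map which, on three parts of the unit sphere, is close to the linear maps
\[
 (x',0)\quad\text{near }\{x''=0\},\qquad (0,-x'')\quad\text{near }\{x'=0\},\qquad \tfrac1{\sqrt2}(-x',x'')\quad\text{in between}.
\]
In the geometry given by its own coefficients, each part sees the other two only as thin cones around subspaces of codimension $m$. These cones have exponentially small capacity. So the direction of $\nabla h$ can change by a fixed amount at every scale, while $|\nabla h|$ hardly decays.

The symmetry of our maps is classical, see the Simons cone in \cite{BDG69} and the joins of Smith \cite{Smi75}. Topological shooting with two parameters goes back at least to McLeod and Serrin \cite{McLSer68}. For linear equations with measurable coefficients, exponentially small H\"older exponents were recently obtained by Guerra \cite{Gue26} from a related effect with two wells. There the coefficients can be chosen, whereas here they are generated by the solution.

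In Section~\ref{sec:maps} we state the main result, reduce the system to ordinary differential equations and carry out the topological argument. It rests on Proposition~\ref{pro:shoot}, which is proved in Section~\ref{sec:profiles}. Section~\ref{sec:transfer} contains the consequences for Calder\'on-Zygmund estimates and for the conjectures mentioned above.

\section{Homogeneous $p$-harmonic Maps}\label{sec:maps}

We first fix some notation. Unless stated otherwise, $c$ and $C$ are positive \emph{absolute} constants, which may differ between occurrences. In particular they do not depend on $p$ or on the dimensions. We write $X\simeq Y$ if $cY\le X\le CY$.

\begin{definition}
A map $h\in W^{1,p}_{\rm loc}(\Omega,\R^n)$ is \emph{$p$-harmonic} if $\int_\Omega A(\nabla h):\nabla\varphi\,dx=0$ for all $\varphi\in C_c^\infty(\Omega,\R^n)$.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
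There are absolute constants $c,M>0$ with the following property. If $\min\{p,d,n\}\ge M$, then there is a non-zero $p$-harmonic map $h\in C^1(\R^d,\R^n)$ which is positively homogeneous of degree $1+\alpha$, where
\[
 0<\alpha\le\frac1p\exp\bigl(-c\min\{p,d,n\}\bigr).
\]
If in addition $n\ge d$ and $p\ge d^2$, then one can achieve $\alpha\le p^{-1}d^{-cd}$. Near the origin $\nabla h$ is not H\"older continuous with any exponent larger than $\alpha$. In particular, \eqref{eq:main} holds.
\end{theorem}

It is a consequence of the following more precise statement.

\begin{theorem}\label{thm:precise}
There is an absolute constant $\eps_0\in(0,\frac12)$ such that the following holds. Let $0<\eps\le\eps_0$, let $m\ge\eps^{-36}$ be an integer, and let $p\ge2+\eps^{-18}m$. Then there exist $\alpha\in(0,\eps^m/p]$ and a $p$-harmonic map $h\in C^1(\R^{2m},\R^{2m})$, positively homogeneous of degree $1+\alpha$, with $\nabla h(x)\ne0$ for all $x\ne0$.
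\end{theorem}

Both theorems are proved in Subsection~\ref{ssec:proof}.

\subsection{Reduction to ordinary differential equations}

Let $m\ge2$, $p>2$ and $\alpha\ge0$. For $x=(x',x'')\in\R^m\times\R^m$ with $x',x''\ne0$ we put
\[
 t:=\log\frac{|x''|}{|x'|},\qquad \sigma:=\frac{|x''|}{|x|},\qquad\kappa:=\frac{|x'|}{|x|},\qquad\chi:=\kappa^2-\sigma^2 .
\]
We regard $\sigma,\kappa,\chi$ as functions of $t\in\R$ and denote $\frac d{dt}$ by a dot. Then $\sigma^2+\kappa^2=1$, $\sigma=\kappa e^t$, $\dot\sigma=\sigma\kappa^2$ and $\dot\kappa=-\kappa\sigma^2$. We look for solutions of the form
\begin{equation}\label{eq:ansatz}
 h(x)=|x|^\alpha\bigl(f(t)\,x',\;g(t)\,x''\bigr).
\end{equation}
Define $\xi,\eta$ by $\dot f=-\sigma^2\xi$ and $\dot g=\kappa^2\eta$. We use the plane vectors
\[
 a:=(\sigma f,\kappa g),\qquad w:=(\sigma\xi,\kappa\eta),\qquad v:=a+w,\qquad a^*:=\sigma\kappa\,(-\kappa f,\sigma g),
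\]
the length $E:=|w|$, and the numbers
\[
 k:=m-1,\qquad\lambda:=\alpha\bigl(2m+p-2+(p-1)\alpha\bigr),\qquad\lambda':=\lambda-2\alpha-\alpha^2 .
\]
Note that $0\le\lambda'\le\lambda$ and $p\alpha\le\lambda$. Since $\alpha\mapsto\lambda$ is an increasing homeomorphism of $[0,\infty)$, we may use $\lambda$ as the parameter. We record that
\begin{equation}\label{eq:astar}
 a^*\cdot w=\sigma^2\kappa^2(g\eta-f\xi),\qquad a^*\cdot v=\sigma^2\kappa^2\bigl(g(g+\eta)-f(f+\xi)\bigr).
\end{equation}

We have $\nabla t=(-x'/|x'|^2,x''/|x''|^2)$. Hence $x\cdot\nabla t=0$, $|\nabla t|=(|x|\sigma\kappa)^{-1}$ and $\Delta t=(m-2)\chi|\nabla t|^2$. Differentiating \eqref{eq:ansatz} gives $|\nabla h|=|x|^\alpha R(t)$ with
\begin{equation}\label{eq:R}
 R^2:=k(f^2+g^2)+(1+\alpha)^2(\kappa^2f^2+\sigma^2g^2)+|v|^2 .
\end{equation}
Where $R>0$, the system is equivalent to $\Delta h+(p-2)(\nabla\log|\nabla h|\cdot\nabla)h=0$. With $y:=(p-2)\dot R/R$ its first $m$ components become
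\[
 \ddot f+\bigl((m-2)\chi-2\sigma^2+y\bigr)\dot f-\sigma^2yf+\lambda\sigma^2\kappa^2f=0 .
\]
The other components follow by exchanging $x'$ and $x''$. So we arrive at
\begin{equation}\label{eq:ode}
\begin{aligned}
 \dot f&=-\sigma^2\xi,&\qquad\dot\xi&=-m\chi\xi-y(f+\xi)+\lambda\kappa^2f,\\
 \dot g&=\kappa^2\eta,&\dot\eta&=-m\chi\eta-y(g+\eta)-\lambda\sigma^2g .
\end{aligned}
\end{equation}

Next we express $y$ in terms of $(f,g,\xi,\eta)$. For an arbitrary function $y$ the equations \eqref{eq:ode} imply
\begin{align}
 \dot v&=-k\chi w-yv-(1+\lambda)a^*,\label{eq:vdot}\\
 \dot w&=-k\chi w-yv+(\sigma^2w_1,-\kappa^2w_2)-\lambda a^*,\label{eq:wdot}
\end{align}
as well as
\[
 \tfrac12\tfrac d{dt}(f^2+g^2)=\chi\,a\cdot w+2a^*\cdot w,\qquad \tfrac12\tfrac d{dt}(\kappa^2f^2+\sigma^2g^2)=a^*\cdot v .
\]
Inserting this into \eqref{eq:R} we get $R\dot R=k(2a^*\cdot w-\chi E^2)-\lambda'a^*\cdot v-y|v|^2$. Therefore the relation $y=(p-2)\dot R/R$ is equivalent to
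\begin{equation}\label{eq:y}
 Ny=k\,(2a^*\cdot w-\chi E^2)-\lambda'a^*\cdot v,\qquad\text{where}\quad N:=\nu+|v|^2,\quad\nu:=\frac{R^2}{p-2}.
\end{equation}
From now on \eqref{eq:y} is the definition of $y$. Then \eqref{eq:ode} is an explicit first order system for $X:=(f,g,\xi,\eta)\ne0$.

We shall also need
\[
 \omega:=(\sigma\kappa)^mR^{p-2},\qquad\mu:=\frac{\dot\omega}\omega=m\chi+y,\qquad J:=\omega\,(g\xi-f\eta).
\]
In these terms \eqref{eq:ode} yields
\begin{equation}\label{eq:flux}
 \tfrac d{dt}(\omega\xi)=\omega f(-y+\lambda\kappa^2),\qquad \tfrac d{dt}(\omega\eta)=\omega g(-y-\lambda\sigma^2),\qquad\dot J=\omega(\xi\eta+\lambda fg).
\end{equation}
The last identity does not contain $y$ explicitly, and it will determine $\lambda$. Finally, $\mu-\chi=k\chi+y$, so \eqref{eq:y} gives
\begin{align}
 N(\mu-\chi)&=k\chi\bigl(\nu+2a\cdot v-|a|^2\bigr)+2k\,a^*\cdot w-\lambda'a^*\cdot v\label{eq:mu1}\\
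 &=k\bigl(\chi(\nu+|a|^2)+2\kappa^4g\eta-2\sigma^4f\xi\bigr)-\lambda'a^*\cdot v .\label{eq:mu2}
\end{align}

\subsection{The shooting problem}\label{ssec:shooting}

We shoot from the subspace $\{x''=0\}$, where $t=-\infty$, to the cone $\{|x'|=|x''|\}$, where $t=0$.

\begin{lemma}\label{lem:ivp}
For $\lambda\ge0$ and $b\in\R$ there is a solution $X$ of \eqref{eq:ode} on $(-\infty,0]$ with $R>0$, which is a $C^1$-function of $z:=\sigma^2\in[0,\frac12]$ and equals $X_0:=(1,b,\lambda/m,0)$ at $z=0$. It is jointly continuous in $(z,\lambda,b)$. If $\lambda=0$, then $X$ is constant. If $b=0$, then $g=\eta=0$.
\end{lemma}

\begin{proof}
Since $\dot z=2z(1-z)$, the system has the form $zX_z=\Phi(z,X)$. By \eqref{eq:astar}, \eqref{eq:R} and \eqref{eq:y}, the map $\Phi$ is smooth near $(0,X_0)$, also with respect to $\lambda$. At $z=0$ we have $y=-k\eta^2/N$. Hence $\Phi(0,X_0)=0$, and $L:=D_X\Phi(0,X_0)$ has only the eigenvalues $0$ and $-m/2$. The substitution $X=X_0+zY$ leads to
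\[
 zY_z+(I-L)Y=\Phi_z(0,X_0)+z\Psi(z,Y)
\]
with smooth $\Psi$. The solutions which are continuous at $z=0$ are those of
\[
 Y(z)=\int_0^1\tau^{-L}\bigl(\Phi_z(0,X_0)+\tau z\,\Psi(\tau z,Y(\tau z))\bigr)\,d\tau .
\]
The matrix $\tau^{-L}$ is integrable on $(0,1)$. So the right-hand side is a contraction on a ball of $C([0,z_0])$ if $z_0$ is small, locally uniformly in $(\lambda,b)$. This gives existence, uniqueness and continuous dependence near $z=0$, and $X_z=Y+zY_z$ is continuous.

For $z>0$ the quantity $R$ is a norm of $X$, and $\Phi$ is smooth and homogeneous of degree one in $X\neq0$. Thus $X$ can neither blow up nor vanish on $[z_0,\frac12]$. The last two claims follow from uniqueness.
\end{proof}

\begin{lemma}[Reflection]\label{lem:reflect}
Let $\lambda>0$. Suppose that the solution from Lemma~\ref{lem:ivp} satisfies
\begin{equation}\label{eq:target}
 f(0)+g(0)=0,\qquad J(0)=0,\qquad g(0)\ne0
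\end{equation}
at $t=0$. Then it extends to $t\in\R$ in such a way that \eqref{eq:ansatz} defines a $p$-harmonic map $h\in C^1(\R^{2m},\R^{2m})$ with $\nabla h(x)\neq0$ for $x\neq0$.
\end{lemma}

\begin{proof}
The $p$-Laplace system is invariant under $h\mapsto-h$ and under the exchange of the two factors $\R^m$ in both domain and target. Hence with $X(t)$ also $-(g,f,\eta,\xi)(-t)$ solves \eqref{eq:ode}. By \eqref{eq:target} we have $f+g=\xi+\eta=0$ at $t=0$. So the two solutions agree there and form one solution on $\R$.

Now $f$ and $g$ are $C^1$-functions of $|x''|^2/|x|^2\in[0,1]$, and $R$ is bounded from below. As $\alpha>0$, we get $h\in C^1(\R^{2m})$ and $\nabla h(x)\ne0$ for $x\neq0$. The map $h$ is a classical solution outside $\{x'=0\}\cup\{x''=0\}$. This set has codimension $m\ge2$ and $A(\nabla h)$ is locally bounded. Cutting off a test function at distance $r$ from it causes an error of order $r^{m-1}$. So $h$ is a weak solution in $\R^{2m}$.
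\end{proof}

For the rest of this section and in Section~\ref{sec:profiles} we work under the assumptions of Theorem~\ref{thm:precise}. That is,
\begin{equation}\label{eq:param}
 \delta:=\eps^9,\qquad m\ge\delta^{-4},\qquad\nu_0:=\frac m{p-2}\le\delta^2,
\end{equation}
and $\eps$ is smaller than an absolute constant. The shooting parameters range over
\[
 (\lambda,b)\in\mathcal P:=[0,\eps^m]\times[0,\delta].
\]
By $o(1)$ we denote any quantity whose modulus is bounded by a function of $\eps$ alone that tends to zero with $\eps$. For example, $1/m$, $m\lambda$, $\alpha$ and $\nu_0\log\nu_0$ are $o(1)$. The symbol $O(\cdot)$ involves only absolute constants.

Let $T\in[-\infty,\log\eps]$ be the largest time such that
\[
 f\ge-\tfrac45\quad\text{and}\quad g\le\delta\qquad\text{on }[-\infty,T].
\]
We single out five subsets of $\mathcal P$:
\begin{gather*}
 \mathcal G:=\{g(T)=\delta,\ f(T)\le-\tfrac35\},\qquad \mathcal A:=\{f(T)\ge-\tfrac35\},\qquad\mathcal B:=\{f(T)=-\tfrac45\},\\
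 \mathcal L:=\{T=\log\eps\},\qquad\mathcal E:=\{\lambda=\eps^m\}.
\end{gather*}
By the definition of $T$ we have $\mathcal P=\mathcal G\cup\mathcal A\cup\mathcal B\cup\mathcal L$. The next proposition contains all the analysis.

\begin{proposition}\label{pro:shoot}
If $\eps$ is sufficiently small, then the following holds.
\begin{enumerate}
\item[(a)] The five sets are closed. Moreover,
\[
 \{\lambda=0\}\cup\{b=\delta\}\subset\mathcal A,\qquad\{b=0\}\subset\mathcal B\cup\mathcal L,\qquad\mathcal E\cap\mathcal L=\emptyset .
\]
\item[(b)] On $\mathcal G$ we have $f(0)=f(T)+o(1)$ and $g(0)=\sqrt{1-f(T)^2}+o(1)$. In particular, $g(0)>0$ on $\mathcal G$, and $f(0)+g(0)$ is positive on $\mathcal G\cap\mathcal A$ and negative on $\mathcal G\cap\mathcal B$.
\item[(c)] We have $J(0)<0$ on $\mathcal G\cap\mathcal E$ and $J(0)>0$ on $\mathcal G\cap\mathcal L$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:precise}}\label{ssec:proof}

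We use the following classical form of Brouwer's theorem. If closed sets $\mathcal C_1,\mathcal C_2,\mathcal C_3$ cover a triangle and $\mathcal C_i$ contains its $i$-th side, then they have a common point. Indeed, otherwise the normalized distances $\dist(\cdot,\mathcal C_i)/\sum_j\dist(\cdot,\mathcal C_j)$ are the barycentric coordinates of a continuous map from the triangle to its boundary. This map sends each side into itself and so has degree one on the boundary, which is impossible.

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
We view $\mathcal P$ as a topological triangle with the sides $\{\lambda=0\}\cup\{b=\delta\}$, $\{b=0\}$ and $\mathcal E$. Put $S:=f(0)+g(0)$ and
\begin{align*}
 \mathcal C_1&:=\mathcal A\cup\bigl(\mathcal G\cap\{S\ge0\}\bigr),\\
 \mathcal C_2&:=\mathcal B\cup\mathcal L\cup\bigl(\mathcal G\cap\{S\le0,\ J(0)\ge0\}\bigr),\\
 \mathcal C_3&:=\mathcal E\cup\bigl(\mathcal G\cap\{J(0)\le0\}\bigr).
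\end{align*}
These sets cover $\mathcal P$. By Lemma~\ref{lem:ivp} and Proposition~\ref{pro:shoot}(a) they are closed and contain the respective sides. So they have a common point $(\lambda,b)$.

Since the point lies in $\mathcal C_3$, it is not in $\mathcal L$, by (a) and (c). Since it lies in $\mathcal C_1$, it is not in $\mathcal B$, by (b) and $\mathcal A\cap\mathcal B=\emptyset$. As a point of $\mathcal C_2$ it therefore belongs to $\mathcal G$ and satisfies $S\le0\le J(0)$. Now (b) and (c) show that it is neither in $\mathcal A$ nor in $\mathcal E$. Using $\mathcal C_1$ and $\mathcal C_3$ once more, we find $S=J(0)=0$.

Moreover, $g(0)>0$ by (b), and $\lambda>0$ because $\{\lambda=0\}\subset\mathcal A$. Lemma~\ref{lem:reflect} provides the map $h$, and $0<p\alpha\le\lambda\le\eps^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:precise} with $\eps=\eps_0$ and
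\[
 m=\bigl\lfloor\min\{d/2,\ n/2,\ \eps_0^{18}(p-2)\}\bigr\rfloor .
\]
For large $M$ this is admissible and $m\ge c\min\{p,d,n\}$. If $n\ge d$ and $p\ge d^2$, we may instead take $m=\lfloor d/2\rfloor$ and $\eps=m^{-1/36}$. In both cases we add $d-2m$ variables on which $h$ does not depend, and $n-2m$ vanishing components. The resulting map is still $p$-harmonic. Its gradient is non-zero and homogeneous of degree $\alpha$, which excludes every larger H\"older exponent at the origin.
\end{proof}

\subsection{Open problems}

For fixed $d$ and $n$ our upper bound for $(p-1)\alpha^*(p,d,n)$ is small, but it does not tend to zero as $p\to\infty$.

\begin{question}
Are there fixed $d$ and $n$ with $\inf_{p>2}(p-1)\,\alpha^*(p,d,n)=0$?
\end{question}

The construction relies on linear pieces of high rank. It gives no information for small $d$ or small $n$.

\begin{question}
Does $\alpha^*(p,d,n)\ge\frac1{p-1}$ hold for all $p>2$ if $\min\{d,n\}\le2$?
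\end{question}

\section{Estimates for the Profiles}\label{sec:profiles}

The purpose of this section is to prove Proposition~\ref{pro:shoot}. For parameters in $\mathcal G$ we shall see that
\[
 f^2+g^2+\frac{|v|^2}m=1+o(1)\qquad\text{on }(-\infty,0].
\]
So the point $(f,g)$ moves fast inside the unit disk and can rest only near the unit circle. It starts near $(1,0)$ and runs almost horizontally to $(f(T),\delta)$. Then it turns, runs almost vertically to the circle, and stays there until $t=0$. We follow these stages one after the other.

\subsection{Departure from the first linear piece}

In this subsection we assume $\lambda>0$ and $T>-\infty$. Let $T_1\le T$ be the largest time such that $f\ge\frac12$ on $(-\infty,T_1]$. Recall that $\sigma\le\eps$ and $g\le\delta$ up to time $T$. If $g>0$, the quotient $\zeta:=\eta/g$ satisfies
\begin{equation}\label{eq:zeta}
 \dot\zeta=-\mu\zeta-y-\lambda\sigma^2-\kappa^2\zeta^2 .
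\end{equation}

\begin{lemma}[Monotonicity]\label{lem:mono}
On $(-\infty,T_1]$ we have $g\geq 0$, $R^2=(1+o(1))m$ and
\[
 -3m\le y<-\lambda\sigma^2,\qquad\xi\ge\frac{\lambda f}m,\qquad0\le f\eta\le g\xi,\qquad\eta\le3\sqrt m\,g .
\]
If $b>0$, then $\eta>0$ on this interval.
\end{lemma}

\begin{proof}
\emph{Step 1: Signs.} As $t\to-\infty$ we have $\eta=O_{p,m}(\sigma^2)$ by Lemma~\ref{lem:ivp}. So \eqref{eq:astar} and \eqref{eq:y} give
\[
 -\frac{Ny}{\sigma^2}\to\frac{2k\lambda}m+\frac{k\lambda^2}{m^2}-\lambda'\Bigl(1+\frac\lambda m-b^2\Bigr)\ge\frac\lambda2,
\]
while the limit of $N$ is $o(1)$. Hence $y<-\lambda\sigma^2$ near $-\infty$. Suppose that this inequality holds on $(-\infty,t)$ for some $t\le T_1$. We show that it also holds at $t$.

Since $\omega\to0$ at $-\infty$, the identities \eqref{eq:flux} show that $\xi>0$, $\eta\ge0$, $g\ge b$ and $J\ge0$ on $(-\infty,t]$. They also give $\eta>0$ if $b>0$. In particular $f\eta\le g\xi$. Both $f$ and $R$ decrease, so $f\le1$ and $R^2\le(1+o(1))m$. Using $\frac d{dt}(\sigma\kappa)^m\le m\kappa^2(\sigma\kappa)^m$ we obtain
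\[
 (\omega\xi)(t)\ge\lambda\,(fR^{p-2})(t)\int_{-\infty}^t\kappa^2(\sigma\kappa)^m\,d\tau\ge\frac\lambda m(\omega f)(t).
\]
Thus $\lambda f\le m\xi$, and hence $\lambda'f(f+\xi)\le(m+1)f\xi$. We also have $g\eta\le4\delta^2f\xi$. Now \eqref{eq:astar} and \eqref{eq:y} imply
\[
 -Ny\ge\frac m2\bigl(\sigma^2f\xi+E^2\bigr)\ge\frac{\lambda\sigma^2}8+\frac m2E^2 .
\]
On the other hand $N\le\nu+2|a|^2+2E^2=o(1)+2E^2$. Therefore $y<-\lambda\sigma^2$ at time $t$. It follows that all the inequalities above hold on $(-\infty,T_1]$.

From $g+\eta\le\frac gf(f+\xi)$ we get $a^*\cdot v\le0$. So
\begin{equation}\label{eq:ylow}
 -Ny\le k\,(2\sigma^2f\xi+E^2)\le3k|v|^2,
\end{equation}
which gives $y\ge-3m$.

\emph{Step 2: The bound for $\eta$.} We may assume $b>0$. By \eqref{eq:mu2} and $N\ge\sigma^2\xi^2$ we have $-\mu\le2m\sigma^2f/\xi$. As $0\le\zeta\le\xi/f$, this yields $-\mu\zeta\le m$. Now \eqref{eq:zeta} gives $\dot\zeta\le4m-\frac12\zeta^2$. Since $\zeta\to0$ at $-\infty$, we conclude $\zeta\le3\sqrt m$.

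\emph{Step 3: The size of $R$.} Let first $t\le\min\{T_1,\log\nu_0\}$, so that $\sigma\le\nu_0$. As long as $\xi\le\frac1{100}$, we have $f=1-o(1)$. Hence $R^2\ge kf^2=(1-o(1))m$ and $\sigma^2/\nu\le2\nu_0$. Moreover, $w_2^2\le(\xi/f)^2\kappa^2g^2\le(\xi/f)^2N$. So \eqref{eq:ylow} shows
\[
 -y\le m\,\frac{\sigma^2(2\xi+\xi^2)}\nu+m\,\frac{\xi^2}{f^2}\le\frac{m\xi}{10}.
\]
Then \eqref{eq:ode} gives $\dot\xi\le-\frac m2\xi+\lambda$, so $\xi\le2\lambda/m$. Thus $\xi$ never reaches $\frac1{100}$ in this range, and there $f=1-o(1)$ and $R^2=(1+o(1))m$.

For later times we use the following consequence of $\frac d{dt}\log R=y/(p-2)$:
\begin{equation}\label{eq:Rconst}
 \text{if $|y|\le Cm$ on $[t',t'']\subset[\log\nu_0,0]$, then }\ \Bigl|\log\frac{R(t'')}{R(t')}\Bigr|\le C\nu_0\log\frac1{\nu_0}=o(1).
\end{equation}
Since $|y|\le3m$, the proof is finished.
\end{proof}

Step~3 also shows that $T_1\ge\log\nu_0$ if $T_1<T$. So \eqref{eq:Rconst} is available in all later stages.

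\begin{lemma}[Instability]\label{lem:time}
We have $T_1\le\log\frac\delta\eps+\frac3m\log\frac1\lambda+1$.
\end{lemma}

\begin{proof}
Let $t_0:=\log(\delta/\eps)$ and assume $T_1>t_0$. On $[t_0,T_1]$ we have $\sigma\ge\delta/(2\eps)$. So $g^2$ and $\nu$ are $o(1)\sigma^2$, and by Lemma~\ref{lem:mono} and \eqref{eq:param}
\[
 N=(1+o(1))\,\sigma^2(f+\xi)^2,\qquad\xi\le R/\sigma=o(1)\,m .
\]
By \eqref{eq:ode},
\[
 N(\dot\xi+\chi\xi)=-k\chi\xi N-(f+\xi)Ny+\lambda\kappa^2fN .
\]
We insert \eqref{eq:y} and use $\lambda'(f+\xi)\,a^*\cdot v\ge-\lambda\kappa^2fN$. This gives
\[
 N(\dot\xi+\chi\xi)\ge2k\sigma^2\kappa^2(f\xi-g\eta)(f+\xi)+k\chi\bigl((f+\xi)E^2-\xi N\bigr).
\]
Since $g(g+2\eta)\le2g^2(f+\xi)/f$, we have
\begin{align*}
 (f+\xi)E^2-\xi N&=-\sigma^2f\xi(f+\xi)+\kappa^2f\eta^2-\kappa^2\xi g(g+2\eta)-\xi\nu\\
 &\ge-(1+o(1))\,\sigma^2f\xi(f+\xi).
\end{align*}
Together with $g\eta\le4\delta^2f\xi$ and $\frac12\le f\le1$ we obtain
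\[
 \dot\xi\ge(1-o(1))\frac{mf\xi}{f+\xi}-\xi\ge\frac m3\,\frac\xi{1+\xi}.
\]
So $\xi+\log\xi$ increases at least at the rate $m/3$. As $\lambda/(2m)\le\xi\le o(1)m$, we find $\frac m3(T_1-t_0)\le\log\frac1\lambda+o(1)m$.
\end{proof}

\subsection{The fast transition}

Inside the unit disk the formulas for $y$ and $\mu$ simplify.

\begin{lemma}\label{lem:fast}
Suppose that at some time $\sigma\le2\eps$, $f^2+g^2\le\frac9{10}$ and $R^2=(1+o(1))m$. Then at this time
\[
 E^2=(1-f^2-g^2+o(1))\,m,\qquad y=-(1+o(1))\,m,\qquad|\mu|\le C\bigl(1+|\dot f|+|\dot g|\bigr)\le C\sqrt m .
\]
\end{lemma}

\begin{proof}
We have $|a|,|a^*|\le1$ and $\nu=o(1)$. So \eqref{eq:R} gives the first claim and $N=(1+o(1))E^2\simeq m$. The other two claims follow from \eqref{eq:y} and \eqref{eq:mu2}.
\end{proof}

\begin{lemma}[Horizontal motion]\label{lem:horizontal}
Let $\lambda>0$ and $T>-\infty$. Then $\xi>0$ on $(-\infty,T]$, and also $\eta>0$ if $b>0$. Moreover,
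\begin{equation}\label{eq:T}
 e^T\le C\eps^8\lambda^{-3/m}.
\end{equation}
If $T_1<T$, then at time $T$ we have $R^2=(1+o(1))m$, $w_1\ge\frac12\sqrt m$ and $\sigma\ge1/(4\sqrt m)$.
\end{lemma}

\begin{proof}
For $T_1=T$ this follows from Lemmata~\ref{lem:mono} and \ref{lem:time}. So let $T_1<T$. Then $f(T_1)=\frac12$. Consider the maximal interval $[T_1,t']\subset[T_1,T]$ on which
\[
 \xi\ge0\qquad\text{and}\qquad-3m\le y\le-\lambda\sigma^2 .
\]
There $-\frac45\le f\le\frac12$, and $R^2=(1+o(1))m$ by \eqref{eq:Rconst}. By \eqref{eq:flux}, $g$ and $\eta$ stay positive if $b>0$. So Lemma~\ref{lem:fast} applies and gives $y=-(1+o(1))m$, $E^2\ge m/3$ and $|\mu|\le C\sqrt m$.

If $b>0$, then \eqref{eq:zeta} yields $\dot\zeta\le C\sqrt m\,\zeta+2m-\frac12\zeta^2$, and so $\zeta\le C\sqrt m$. Thus in any case $0\le\eta\le C\delta\sqrt m$. It follows that $w_1\ge\frac12\sqrt m$. Hence the inequalities defining $t'$ are strict, and $t'=T$.

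On $(-\infty,T_1]$ we have $-\dot f=\sigma w_1\le\sigma R\le2\sqrt m\,\dot\sigma$. Since $f$ drops by $\frac12$, this gives $\sigma(T_1)\ge1/(4\sqrt m)$. On $[T_1,T]$ we have $-\dot f\ge\frac12\sqrt m\,\dot\sigma$. Therefore $\sigma(T)\le\sigma(T_1)+3/\sqrt m\le13\,\sigma(T_1)$. Now \eqref{eq:T} follows from Lemma~\ref{lem:time}.
\end{proof}

Until the end of Subsection~\ref{ssec:sign} we assume $(\lambda,b)\in\mathcal G$. Then $\lambda,b>0$ by Lemma~\ref{lem:ivp}, and $-\infty<T_1<T$.

\begin{lemma}[Vertical motion]\label{lem:vertical}
There is a time $T_2\in(T,T+(\eps m)^{-1/2}]$ at which
\[
 g=\tfrac12,\qquad f=f(T)+o(1),\qquad R^2=(1+o(1))m,\qquad w_1\simeq w_2\simeq\sqrt m .
\]
\end{lemma}

\begin{proof}
Let $[T,T_2]\subset[T,T+(\eps m)^{-1/2}]$ be the maximal interval on which $g\le\frac12$ and $-3m\le y\le-\lambda\sigma^2$. Its length is $o(1)$, so $\sigma=(1+o(1))\sigma(T)\le2\eps$ there. By \eqref{eq:flux} we have $\eta>0$, and $g$ increases strictly. By \eqref{eq:Rconst} we have $R^2=(1+o(1))m$. Hence $|\dot f|\le\sigma E\le C\eps\sqrt m$ and $\int_T^{T_2}|\dot f|\,dt\le C\sqrt\eps$. In particular
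\[
 f^2+g^2\le\tfrac{16}{25}+\tfrac14+o(1)\le\tfrac9{10}.
\]
Lemma~\ref{lem:fast} gives $y=-(1+o(1))m$, so the condition on $y$ does not end the interval. It also gives $\int_T^{T_2}|\mu|\,dt\le C$, that is, $\omega\simeq\omega(T)$.

Now \eqref{eq:flux} implies $\frac d{dt}(\omega\eta)^2\ge m\omega^2g\eta\ge cm\,\omega(T)^2g\dot g$. Therefore
\begin{equation}\label{eq:etalow}
 \eta\ge c\sqrt m\,\sqrt{g^2-\delta^2},\qquad\text{and hence}\qquad g(t)\ge\delta\cosh\bigl(c\sqrt m\,(t-T)\bigr).
\end{equation}
Since $\eps^9\cosh(c\eps^{-1/2})>1$ for small $\eps$, we must have $g(T_2)=\frac12$. Then \eqref{eq:etalow} shows $w_2(T_2)\ge c\sqrt m$. Finally, $|\frac d{dt}(\omega\xi)|\le Cm\,\omega(T)$ by \eqref{eq:flux}. With Lemma~\ref{lem:horizontal} and $\sigma(T)\le\eps$ we get
\[
 (\omega\xi)(T_2)\ge\omega(T)\Bigl(\frac{\sqrt m}{2\sigma(T)}-C\sqrt{\frac m\eps}\Bigr)\ge\omega(T)\,\frac{\sqrt m}{4\sigma(T)} .
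\]
So $w_1(T_2)\ge c\sqrt m$. The upper bounds for $w_1,w_2$ follow from Lemma~\ref{lem:fast}.
\end{proof}

For later use we note that Lemmata~\ref{lem:horizontal} and \ref{lem:vertical} imply
\begin{equation}\label{eq:T2}
 \frac1{4\sqrt m}\le e^T\le e^{T_2}\le2e^T\le2\eps,\qquad\text{in particular}\quad|T_2|\le\log m .
\end{equation}

\subsection{Arrival at the second linear piece}

We show next that $E$ becomes very small shortly after $T_2$ and stays small. In order to control $J$ we also need a weighted estimate. The suitable quantity is
\[
 G:=\omega E^2(1+E).
\]
The function $E$ is locally Lipschitz, and inequalities for $\dot E$ are meant almost everywhere.

\begin{lemma}[Relaxation]\label{lem:relax}
There are absolute constants $t_*<0$ and $C_*>0$ such that the following holds with $T_3:=T_2+C_*/\sqrt m$.
\begin{enumerate}
\item[(a)] On $[T_2,0]$ we have $f=f(T)+o(1)$, $\frac12-o(1)\le g\le1+o(1)$, $R^2=(1+o(1))m$ and $|y|\le Cm\min\{1,E\}+C\lambda$.
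\item[(b)] We have $E\le2\sqrt m$ on $[T_2,T_3]$ and $E\le1/m$ on $[T_3,0]$.
\item[(c)] We have $\dot G\le-cm\,\omega E^2+Cm\lambda\omega$ on $[T_2,t_*]$, and $\dot G\le CmG+C\lambda\omega$ on $[t_*,0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:vertical} there is an absolute constant $c_1\in(0,\frac12)$ such that $v(T_2)$ lies in the closed convex cone $K:=\{v\in\R^2:v_2\ge c_1|v|\}$. In Steps~1 and 2 we require finitely many times that $\sigma(t_*)$ is smaller than an absolute constant. The constants in these steps do not depend on $t_*$. This fixes $t_*$. Afterwards $\eps$ is taken so small that $t_*-T_3\ge\frac12\log\frac1\eps$.

Let $[T_2,t']\subset[T_2,t_*]$ be the maximal interval on which $|f|\le1$ and $0.49\le g\le2$. There
\[
 |a_1|\le\sigma,\qquad0.45\le a_2\le2,\qquad|a^*|\le3\sigma .
\]

\emph{Step 1: The vector $v$ stays in $K$ and away from zero.} Equation \eqref{eq:vdot} can be written as
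\[
 \dot v=\Gamma-(\mu-\chi)v,\qquad\Gamma:=k\chi a-(1+\lambda)a^* .
\]
We have $\Gamma_2\ge m/4$ and $|\Gamma_1|\le Cm\sigma$, so $\Gamma\in K$. By variation of constants $v$ stays in $K$. Since $\sigma(t_*)$ is small, it follows that
\begin{equation}\label{eq:av}
 a\cdot v\ge c|v|\qquad\text{and}\qquad\Gamma\cdot v\ge cm|v| .
\end{equation}
Suppose that $|v|=\frac1{10}$ at some time. Then $\nu=o(1)$ by \eqref{eq:R}, and $2a\cdot v-|a|^2\le-\frac1{10}$. So \eqref{eq:mu1} shows $\mu-\chi<0$, and $|v|$ is strictly increasing at that time. As $|v(T_2)|\simeq\sqrt m$, we conclude $|v|\ge\frac1{10}$ on $[T_2,t']$.

Hence $|v|\simeq1+E$, and \eqref{eq:y} gives the bound for $y$ in (a). By \eqref{eq:Rconst} we get $R^2=(1+o(1))m$. This implies $g\le1+o(1)$, $E\le2\sqrt m$, $\nu=o(1)$ and $N\simeq(1+E)^2$.

\emph{Step 2: Differential inequalities.} By \eqref{eq:wdot} and \eqref{eq:y},
\begin{align*}
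 E\dot E&\le-k\chi E^2-y\,w\cdot v+E^2+C\lambda E,\\
 -y\,w\cdot v&\le k\chi E^2\,\frac{w\cdot v}N+\frac{Cm\sigma E^2}{1+E}+C\lambda E .
\end{align*}
Since $N-w\cdot v=\nu+a\cdot v$, we obtain
\begin{equation}\label{eq:Edot}
 \dot E\le E\Bigl(-k\chi\,\frac{\nu+a\cdot v}N+\frac{Cm\sigma}{1+E}+1\Bigr)+C\lambda .
\end{equation}
From \eqref{eq:mu1} we get
\begin{equation}\label{eq:muup}
 \mu\le k\chi\,\frac{\nu+2a\cdot v-|a|^2}N+\frac{Cm\sigma}{1+E}+C .
\end{equation}
Note that $1=o(1)\,m/(1+E)$, because $E\le2\sqrt m$. So for small $\sigma(t_*)$ the estimates \eqref{eq:av} and \eqref{eq:Edot} give
\begin{equation}\label{eq:Edecay}
 \dot E\le-cm\,\frac E{1+E}+C\lambda .
\end{equation}
Put $\vartheta:=E/(1+E)$. Then $\dot G=\mu G+(2+\vartheta)\,\omega E(1+E)\dot E$. When we insert \eqref{eq:Edot} and \eqref{eq:muup}, the term $2a\cdot v$ cancels and we find
\[
 \dot G\le G\Bigl(-k\chi\,\frac{|a|^2+\vartheta\,a\cdot v}N+\frac{Cm\sigma}{1+E}+C\Bigr)+C\lambda\omega E(1+E).
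\]
By \eqref{eq:av} we have $|a|^2+\vartheta\,a\cdot v\ge c(1+E)$. So for small $\sigma(t_*)$ the bracket is at most $-cm/(1+E)$. This proves the first inequality of (c) on $[T_2,t']$.

\emph{Step 3: We have $t'=t_*$.} By \eqref{eq:Edecay}, the function $E+\log E$ decreases at least at the rate $cm$ wherever $E\ge\lambda$. Hence
\begin{equation}\label{eq:Eexp}
 E(t)\le\max\bigl\{\lambda,\ \exp\bigl(C\sqrt m-cm(t-T_2)\bigr)\bigr\}.
\end{equation}
For suitable $C_*$ this gives $E\le1/m$ for $t\ge T_3$. We have $|\dot f|\le\sigma E$. Since $v_2\ge0$, we also have $\dot g=\kappa w_2\ge-\min\{2,E\}$. We integrate separately before and after $T_3$ and use \eqref{eq:T2}. The result is
\[
 |f-f(T_2)|\le C\eps+\frac{\log m}m,\qquad g\ge\frac12-\frac C{\sqrt m}-\frac{\log m}m .
\]
So the inequalities defining $t'$ are strict, and $t'=t_*$. Moreover, \eqref{eq:Eexp} shows $E(t_*)\le\eps^{cm}$.

\emph{Step 4: The interval $[t_*,0]$.} As long as $E\le1/m$, the functions $f$ and $g$ change by at most $|t_*|/m$. Hence $|v|\ge\kappa g-E\ge\frac14$. Then \eqref{eq:y} and \eqref{eq:wdot} give
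\[
 |y|\le C(mE+\lambda),\qquad|\mu|\le Cm,\qquad\dot E\le C(mE+\lambda).
\]
By Gronwall's lemma $E\le e^{Cm}\eps^{cm}$, which is less than $1/m$ for small $\eps$. So these estimates hold up to $t=0$. Together with \eqref{eq:Rconst} they imply the remaining claims.
\end{proof}

\subsection{The sign of $J$}\label{ssec:sign}

After the transition $J$ is positive. Later on $fg<0$, so by \eqref{eq:flux} the term $\lambda\omega fg$ pushes $J$ down. The weight $\omega$ grows by a factor of roughly $e^{m|T|}$. This is why an exponentially small $\lambda$ suffices.

\begin{lemma}\label{lem:sign}
If $\lambda=\eps^m$, then $J(0)<0$. If $T=\log\eps$, then $J(0)>0$.
\end{lemma}

\begin{proof}
Put $\omega_2:=\omega(T_2)$. Lemma~\ref{lem:relax}(a),(b) and \eqref{eq:T2} give $\int_{T_2}^0E\,dt\le C$ and $\int_{T_2}^0|y|\,dt\le C\sqrt m$. The second bound implies
\begin{equation}\label{eq:omega}
 \frac{\omega(t)}{\omega_2}=\Bigl(\frac{(\sigma\kappa)(t)}{(\sigma\kappa)(T_2)}\Bigr)^me^{O(\sqrt m)}\qquad\text{for }t\in[T_2,0].
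\end{equation}
Since $f(T_2)<0$, Lemma~\ref{lem:vertical} shows
\begin{equation}\label{eq:JT2}
 J(T_2)\simeq\sqrt m\,e^{-T}\omega_2 .
\end{equation}
We eliminate $\xi$ from the last identity in \eqref{eq:flux} by means of $\omega\xi=(J+\omega f\eta)/g$. On $[T_2,0]$ this leads to the linear equation
\[
 \dot J=\frac\eta g\,J-\frac{|f|}g\,\omega\,(\eta^2+\lambda g^2).
\]
Here $|f|\simeq g\simeq1$ and $\int_{T_2}^0|\eta|\,dt\le C$. Hence $J(0)$ has the same sign as
\begin{equation}\label{eq:Jsign}
 J(T_2)-I,\qquad\text{for some}\quad I\simeq\int_{T_2}^0\omega\,(\eta^2+\lambda)\,dt .
\end{equation}

\emph{Case $\lambda=\eps^m$:} By \eqref{eq:T} we have $e^T\le C\eps^5$. So \eqref{eq:omega} gives $\omega\ge(c\eps^{-5})^m\omega_2$ on $[-1,0]$, and therefore $I\ge\eps^{-m}\omega_2$. On the other hand $J(T_2)\le Cm\,\omega_2$ by \eqref{eq:JT2} and \eqref{eq:T2}. Thus $J(0)<0$.

\emph{Case $T=\log\eps$:} Now \eqref{eq:T} gives $\lambda\le(C\eps^7)^{m/3}$, and \eqref{eq:omega} gives $\omega\le(C/\eps)^m\omega_2$. Hence
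\[
 \lambda\omega\le\eps^m\omega_2\qquad\text{on }[T_2,0].
\]
We have $G(T_2)\le Cm^{3/2}\omega_2$. Integrating the first inequality of Lemma~\ref{lem:relax}(c), we obtain
\[
 \int_{T_2}^{t_*}\omega E^2\,dt\le C\sqrt m\,\omega_2\qquad\text{and}\qquad G(T_3)\le Cm^{3/2}\omega_2 .
\]
On $[T_3,t_*]$ we have $G\le2\omega E^2$, so $\dot G\le-cmG+Cm\eps^m\omega_2$. This interval has length at least $\frac12\log\frac1\eps$. Therefore $G(t_*)\le\eps^{cm}\omega_2$. The second inequality of Lemma~\ref{lem:relax}(c) then yields $\omega E^2\le G\le e^{Cm}\eps^{cm}\omega_2\le\omega_2$ on $[t_*,0]$.

Since $\eta^2\le2E^2$, we have shown $I\le C\sqrt m\,\omega_2$. But $J(T_2)\ge c\,\eps^{-1}\sqrt m\,\omega_2$ by \eqref{eq:JT2}. So \eqref{eq:Jsign} gives $J(0)>0$ for small $\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:shoot}}

It remains to collect the results.

\begin{proof}[Proof of Proposition~\ref{pro:shoot}]
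(a) By Lemma~\ref{lem:ivp}, $f$ and $g$ are continuous on $[-\infty,0]\times\mathcal P$. So $T\colon\mathcal P\to[-\infty,\log\eps]$ is upper semicontinuous, and $\mathcal L$ is closed.

Let $\lambda>0$. By Lemma~\ref{lem:horizontal}, $f$ is strictly decreasing up to time $T$, and $g$ is strictly increasing or identically zero. Thus $f>-\frac45$ and $g<\delta$ on $[-\infty,T)$. Hence $T$ is also lower semicontinuous at such parameters, and $f(T)$, $g(T)$ are continuous there. For $\lambda=0$ the profiles are constant. So $f(T)$ and $g(T)$ are continuous at these parameters too, whatever the behavior of $T$. It follows that all five sets are closed.

If $\lambda=0$, then $f(T)=1$. If $\lambda>0$ and $b=\delta$, then $T=-\infty$, since otherwise $g$ would increase strictly from the value $\delta$. So again $f(T)=1$. If $b=0$, then $g=0$, and so $f(T)=-\frac45$ or $T=\log\eps$. If $\lambda=\eps^m$, then $e^T\le C\eps^5<\eps$ by \eqref{eq:T}.

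(b) By Lemma~\ref{lem:relax} we have $f(0)=f(T)+o(1)$, $g(0)\geq\frac12-o(1)$, $E(0)\le1/m$ and $R(0)^2=(1+o(1))m$. Now \eqref{eq:R} gives $f(0)^2+g(0)^2=1+o(1)$. In particular, $f(0)+g(0)$ equals $\frac15+o(1)$ if $f(T)=-\frac35$, and $-\frac15+o(1)$ if $f(T)=-\frac45$.

(c) This is Lemma~\ref{lem:sign}.
\end{proof}

\section{Limits of the Regularity Transfer}\label{sec:transfer}

We return to the Calder\'on-Zygmund problem \eqref{eq:CZ}. Let $\bfB^s_{\varrho,q}(B)$ and $\bfF^s_{\varrho,q}(B)$ be the Besov and Triebel-Lizorkin spaces on a ball $B$, with $\varrho<\infty$ in the second case, see \cite{RunSic96}. For $s\in(0,1)$ they include $C^{0,s}=\bfB^s_{\infty,\infty}$. For $1\le r<\infty$ let
\[
 \osc_r(H,B):=\Bigl(\frac1{|B|}\int_B|H-\langle H\rangle_B|^r\,dx\Bigr)^{\frac1r},
\]
where $\langle H\rangle_B$ is the mean value of $H$ over $B$.

\begin{theorem}\label{thm:transfer}
For every $s\in(0,1)$ there is a number $M_s$ with the following property. If $p,d,n\ge M_s$, then there is a $p$-harmonic map $h\colon\R^d\to\R^n$ such that for each $H\in\{\nabla h,\,V(\nabla h),\,A(\nabla h)\}$ and each ball $B$ centered at the origin the following holds.
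\begin{enumerate}
\item[(a)] For $\varrho\in[M_s,\infty]$ and $q\in(0,\infty]$, the function $H$ belongs to none of the spaces $\bfB^s_{\varrho,q}(B)$, $\bfF^s_{\varrho,q}(B)$ and $W^{1,\varrho}(B)$.
\item[(b)] For $1\le r<\infty$ we have $\theta^{-s}\osc_r(H,\theta B)\to\infty$ as $\theta\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix an integer $m\ge\eps_0^{-36}$ with $\eps_0^m<s/2$, and put $M_s:=\max\{4m/s,\ 2+\eps_0^{-18}m\}$. Let $h$ be the map from Theorem~\ref{thm:precise} with $\eps=\eps_0$, extended as in the proof of Theorem~\ref{thm:main}. Then $H$ is continuous and depends only on $\bar x=(x_1,\dots,x_{2m})$. It vanishes exactly for $\bar x=0$. It is homogeneous of a degree $\beta\in\{\alpha,\frac p2\alpha,(p-1)\alpha\}$, so $0<\beta<s/2$. Thus $\osc_r(H,\theta B)=\theta^\beta\osc_r(H,B)>0$, which proves (b).

Let $e_1$ be the first unit vector. Since $H(e_1)\ne H(0)$, there is $\gamma>0$ with $|H(x+e_1)-H(x)|\ge\gamma$ for $|\bar x|\le\gamma$. By scaling, $|H(x+\tau e_1)-H(x)|\ge\gamma\tau^\beta$ for $|\bar x|\le\gamma\tau$. So for small $\tau>0$
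\[
 \|H(\cdot+\tau e_1)-H\|_{L^\varrho(\frac12B)}\ge c(h,\varrho,B)\,\tau^{\beta+2m/\varrho},\qquad\text{and}\qquad\beta+\frac{2m}\varrho<s .
\]
All spaces in (a) embed into $\bfB^s_{\varrho,\infty}(B)$. For a function in this space the left-hand side is bounded by a multiple of $\tau^s$. This proves (a).
\end{proof}

Since $F=0$ in these examples, Theorem~\ref{thm:transfer} shows that the decay estimates and the regularity transfer of \cite[Theorems~2.2, 3.1 and 4.1]{BDW20} do not extend to all systems with $p>2$, even if the range $(0,1)$ of exponents is replaced by any smaller fixed interval. For $\mathbf X=C^{0,s}$, Theorem~\ref{thm:main} shows more precisely that \eqref{eq:CZ} requires $s\le\exp(-c\min\{p,d,n\})$ once $\min\{p,d,n\}\ge M$.

\begin{corollary}\label{cor:conj}
Let $\min\{p,d,n\}\ge M$. Then there is a $p$-harmonic map $h\colon\R^d\to\R^n$ such that $h\notin C^{1,\frac1{p-1}}_{\rm loc}(\R^d)$, and neither $A(\nabla h)$ nor $V(\nabla h)$ is locally Lipschitz continuous. In particular, the vectorial $C^{p'}$-conjecture and \cite[Conjecture~2.28]{BDW20} are false for all these $p$, $d$ and $n$.
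\end{corollary}

\begin{proof}
For the map from Theorem~\ref{thm:main}, the non-zero functions $\nabla h$, $V(\nabla h)$ and $A(\nabla h)$ are homogeneous of the degrees $\alpha<\frac1{p-1}$, $\frac p2\alpha<1$ and $(p-1)\alpha<1$.
\end{proof}

\begin{remark}
Fix $d\ge M$ and let $p$ be large depending on $d$. By \cite[Theorems~1.1 and 1.2]{MWZ26}, the $C^{p'}$-conjecture is then true for $n=1$, and every entire scalar $p$-harmonic function growing at most like $|x|^{p'}$ is affine. By Theorem~\ref{thm:main} both statements fail for the same $p$ and $d$ if $n\ge M$. So any proof of the scalar conjecture for all $p$ and $d$ has to use more than the structure which the equation shares with the system.
\end{remark}

\begin{remark}
Cianchi and Maz'ya \cite{CiaMaz19} proved that for systems with $p\ge2$ the assumption $\divergence F\in L^2$ implies $A(\nabla u)\in W^{1,2}_{\rm loc}$. Theorem~\ref{thm:transfer} with $s=\frac12$ shows that the corresponding statement with $L^\varrho$ and $W^{1,\varrho}$ is false as soon as $\varrho$, $p$, $d$ and $n$ exceed an absolute constant.
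\end{remark}

\end{document}
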